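\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\title{The BMM symmetrising trace conjecture via straight segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the symmetrising trace conjecture of Brou\'e, Malle and Michel
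for the group $G_{13}$, a theorem of Boura, Chavli and Chlouveraki. The proof needs no computer,
no presentation of the braid group and no previously known basis of the Hecke algebra.
It applies unchanged to every complex reflection group.
\end{abstract}

\maketitle

\section{Introduction}

The Iwahori--Hecke algebra of a finite Coxeter group has a standard basis indexed by the group,
and the coefficient of $1$ in this basis is a symmetrising trace. The usual proofs of both facts rest on
reduced expressions, for which complex reflection groups have no good substitute.

Shephard and Todd \cite{ShTo} sorted the irreducible complex reflection groups into a series $G(de,e,n)$ and
exceptional groups $G_4,\ldots,G_{37}$. Three of the exceptional groups of rank $2$ are generated by reflections of
order $2$, namely $G_{12}$, $G_{13}$ and $G_{22}$. Of these, $G_{13}$ alone has two classes of reflections,
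so its Hecke algebra has four parameters instead of two.

Brou\'e, Malle and Rouquier \cite{BMR} defined the generic Hecke algebra $\cH(W)$ of a complex reflection group $W$
and conjectured that it is free of rank $|W|$. Brou\'e, Malle and Michel \cite{BMM} conjectured that it
has a canonical symmetrising trace. The first conjecture was settled case by case by many authors, the case of
$G_{13}$ being due to Chavli \cite{Ch17}. After the work of Malle and Michel \cite{MM10}, which covers $G_{12}$ and $G_{22}$,
and the treatment of $G_4,\ldots,G_8$ in \cite{BCCK}, the second conjecture was proved for $G_{13}$ by
Boura, Chavli and Chlouveraki \cite{BCC}. They start from Chavli's basis and $25$ rewriting rules, and compute a
$96\times 96$ Gram matrix by machine. Chavli and Pfeiffer \cite{ChPf} gave a second computer proof,
valid for $G_4,\ldots,G_{15}$. Recently Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP} completed the proof
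for all complex reflection groups, with a computer verification for each non-real exceptional group.

In this article we replace these computations by a geometric argument which does not distinguish $G_{13}$ from any other group.
A braid is a path that avoids the reflecting hyperplanes. We consider the $|W|$ straight segments from a point $x$
to the points of an orbit $Wy$, and we let $x$ move. When one segment sweeps across a reflecting hyperplane, the Hecke relation shows that
it is multiplied by a unit, modulo \emph{shorter} segments. It follows that the segments span the Hecke algebra. It also follows that,
for $x$ near $-y$, the span of all the segments but the longest is well defined. This span gives the kernel of the trace.
Moving $y$ proves the trace property, ordering the segments by length gives a triangular pairing, and running
the segments backwards proves the condition on inverting the parameters.
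Apart from the facts needed to define $\cH(W)$, we quote only the case-free lower bound on its rank from \cite{BMR}
(Theorem \ref{span} below), which is used in \cite{BCC} too.

Some of the ideas come from other settings. To order an orbit by distance from $x$ is to order it by the real part of a linear form.
We took this ordering from the Picard--Lefschetz arguments of Grinberg \cite{Gr} and of Grinberg, Vilonen and Xue \cite{GVX1,GVX2},
and our triangular pairing imitates the Seifert form of Picard--Lefschetz theory. Honda, Krutowski, Tian and Yuan \cite{HKTY1}
obtain Hecke algebras by flowing paths towards geodesics, with an extra term at each crossing; see also their work \cite{HKTY2} on
orbifold Hecke algebras. Allcock and Basak \cite{AB} use geodesic segments and nearby mirrors to find generators of braid-like groups.
No result of these papers is needed here.

\section{Preliminaries}

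\subsection{Complex reflection groups}
Throughout, $V$ is a finite dimensional complex vector space and $W\subset \mathrm{GL}(V)$ is a finite group generated by
pseudo-reflections. We fix a $W$-invariant Hermitian norm $|\cdot|$ on $V$. Let $\cA$ be the set of reflecting hyperplanes.
For $H\in\cA$, let $\alpha_H$ be a linear form with kernel $H$. The pointwise stabiliser of $H$ is cyclic, of order $e_H$ say,
and it has a generator $s_H$ with $\alpha_H\circ s_H=\exp(2\pi i/e_H)\,\alpha_H$.
For $G_{13}$ we have $\dim V=2$, $|W|=96$ and $e_H=2$ for all $H$.

The \emph{angle} of a path around $H$ is the total variation of $\arg\alpha_H$ along it, counted with sign. We shall use the following fact.
\begin{itemize}
\item[($*$)] If $Y\subset V$ is convex and open and meets $H$, then two paths in $Y\setminus H$ with the same endpoints and the same
angle are homotopic in $Y\setminus H$.
\end{itemize}
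Indeed, homotheties centred at a point of $Y\cap H$ shrink any loop of $Y\setminus H$ into $\Omega\setminus H$,
where $\Omega \subset Y$ is a ball centred at that point, and $\alpha_H\colon\Omega\setminus H\to\CC^\times$ is a homotopy equivalence.

\subsection{Braid groups}
By a theorem of Steinberg \cite[Corollary 1.6]{St}, $W$ acts freely on $X:=V\setminus\bigcup_{H\in\cA}H$.
For $x,y\in X$, let $B(x,y)$ be the set of homotopy classes of paths in $X/W$ from the image of $x$ to the image of $y$.
We compose paths from left to right. A path in $X$ from a point of $Wx$ to a point of $Wy$ defines an element of $B(x,y)$,
and its translates by $W$ define the same element. Every element of $B(x,y)$ comes from a path in $X$ from $x$ to $wy$, for a unique $w\in W$.

Fix a base point $y_0\in X$. The \emph{braid group} is $B(W):=B(y_0,y_0)$, and the element $w$ just described gives the
natural surjection $B(W)\to W$. We write $\bpi\in B(W)$ for the loop $t\mapsto \exp(2\pi i t)y_0$, $0\le t\le 1$.

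Let $\Omega$ be an open ball that is centred on $H\in\cA$ and meets no other reflecting hyperplane, and let $c$ be a path in $X$ from $y$ to a point
$y'\in\Omega\setminus H$. Follow $c$, then a path in $\Omega\setminus H$ of angle $2\pi/e_H$ from $y'$ to $s_Hy'$, and then
the path $s_H(c)$ backwards. The elements $\bs\in B(y,y)$ obtained in this way are the \emph{braided reflections} around $H$ based at $y$.

\subsection{Hecke algebras}
Let $R:=\ZZ[{\rm v}_{H,k}^{\pm1}]$, where $H\in\cA$, $1\le k\le e_H$, and ${\rm v}_{wH,k}={\rm v}_{H,k}$ for all $w\in W$. Set
\[
P_H(\xi):=\prod_{k=1}^{e_H}(\xi-{\rm v}_{H,k})=\xi^{e_H}-\sum_{j=0}^{e_H-1}a_{H,j}\,\xi^j ,
\]
and note that $a_{H,0}\in R^\times$. The \emph{generic Hecke algebra} $\cH(W)$ is obtained from the group algebra $RB(W)$
by imposing $P_H(\bs)=0$ for every $H$ and every braided reflection $\bs$ around $H$. The image of $b\in B(W)$ is written $T_b$.

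It is convenient to let the endpoints vary. Let $\cH(x,y)$ be the free $R$-module on $B(x,y)$ modulo the span of all
$\gamma\,P_H(\bs)\,\gamma'$, where $\bs$ is a braided reflection around some $H$ based at some $z\in X$, $\gamma\in B(x,z)$ and $\gamma'\in B(z,y)$.
We use the same symbol for a path and for its class in $\cH(x,y)$. This module depends only on the orbits of $x$ and $y$,
composition of paths induces products $\cH(x,z)\times\cH(z,y)\to\cH(x,y)$, and $\cH(y_0,y_0)=\cH(W)$.

A path $(\gamma,\eta)$ in $X\times X$ from $(x,y)$ to $(x',y')$ gives an isomorphism
\[
\cH(x,y)\longrightarrow\cH(x',y'),\qquad h\longmapsto \gamma^{-1}h\,\eta,
\]
which we call \emph{transport}. It depends only on the homotopy class of the path. On a convex subset of $X\times X$
we therefore identify all the modules $\cH(x,y)$ by transport. This gives a meaning to the statement that a family of elements, or of submodules,
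is (locally) constant. For instance, let $[x,q]$ denote the straight segment from $x$ to $q$. For $w\in W$, the element
$[x,wy]\in\cH(x,y)$ is locally constant on the open set of pairs $(x,y)$ with $[x,wy]\subset X$.

\section{Conjectures}

\subsection{The BMR freeness conjecture}
The first conjecture comes from \cite[\S4]{BMR}.

\begin{conj}\label{free}
As an $R$-module, $\cH(W)$ is free of rank $|W|$.
\end{conj}

We do not assume it. We use only the following criterion; see \cite[proof of Theorem 4.24]{BMR} or \cite[Proposition 2.4]{Mar}.

\begin{thm}\label{span}
Any family of $|W|$ elements that spans $\cH(W)$ over $R$ is a basis.
\end{thm}

The reason is that the monodromy of the Knizhnik--Zamolodchikov connection deforms the regular representation of $W$ into a cyclic
$\cH(W)$-module of rank $|W|$ over a power series ring containing $R$. This argument is the same for all $W$ and does not involve traces.

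\subsection{The BMM symmetrising trace conjecture}
Let $r\mapsto r^*$ be the ring automorphism of $R$ that inverts every ${\rm v}_{H,k}$.
The second conjecture is \cite[2.1]{BMM}, in the form considered in \cite{BCC}.

\begin{conj}\label{sym}
There is an $R$-linear map $\tau\colon\cH(W)\to R$ with the following properties.
\begin{enumerate}
\item The bilinear form $(h,h')\mapsto\tau(hh')$ is symmetric, and its Gram matrix in a basis of $\cH(W)$ is invertible over $R$.
\item The specialisation ${\rm v}_{H,k}\mapsto\exp(2\pi i k/e_H)$, which turns $\cH(W)$ into the group algebra of $W$,
turns $\tau$ into the form $w\mapsto\delta_{1w}$.
\item For all $b\in B(W)$, we have $\tau(T_{b^{-1}})^*=\tau(T_{b\bpi})/\tau(T_{\bpi})$.
\end{enumerate}
\end{conj}

The \emph{lifting conjecture} of Malle and Michel \cite[Conjecture 2.6]{MM10} asks in addition for lifts $b_w\in B(W)$
of the elements $w\in W$ such that $b_1=1$ and $\tau(T_{b_w})=\delta_{1w}$.

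\section{Results}

\begin{thm}\label{main}
Conjecture \ref{sym} is true for $G_{13}$, and for every other complex reflection group.
\end{thm}

We begin by defining $\tau$. Call a pair $(x,y)\in X\times X$ \emph{generic} if
\[
\alpha_H(x)/\alpha_H(wy)\notin\RR\qquad\text{for all } H\in\cA \text{ and } w\in W .
\]
In this case all the segments $[x,wy]$ and $[x,-wy]$ lie in $X$. For fixed $y$, the condition says that $x$ avoids the finitely many real
hyperplanes $H+\RR wy$, which we call the \emph{walls} of $y$. So the generic pairs form a dense open subset of $X\times X$.
Since $W$ permutes the forms $\alpha_H$ up to scalars, this subset is preserved by $W\times W$ and by the exchange of $x$ and $y$.

The pair $(\exp(it)y_0,y_0)$ is generic for all but finitely many $t\in[0,\pi]$. Choose $\theta\in(0,\pi)$ such that it is generic for all
$t\in[\theta,\pi)$. Let $x_\theta:=\exp(i\theta)y_0$, let $c_\theta$ be the arc $t\mapsto\exp(it)y_0$, $0\le t\le\theta$, and set
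\[
b_w:=c_\theta\,[x_\theta,wy_0]\in B(W)\qquad(w\in W).
\]
The braid $b_w$ is a lift of $w$, and it does not change as $\theta$ increases towards $\pi$. We have $b_1=1$, because this loop lies in the
convex subset $\{\lambda y_0\mid\lambda\ne0,\ 0\le\arg\lambda\le\theta\}$ of $X$.

\begin{thm}\label{basis}
For every generic pair $(x,y)$, the segments $[x,wy]$, $w\in W$, form an $R$-basis of $\cH(x,y)$.
In particular, $(T_{b_w})_{w\in W}$ is an $R$-basis of $\cH(W)$.
\end{thm}

Granting this, we define $\tau$ by
\[
\tau(T_{b_w}):=\delta_{1w}.
\]
Condition (2) holds because $T_{b_w}$ specialises to $w$. We prove Theorem \ref{basis} in \S\ref{sec:basis}, Condition (1) in \S\ref{sec:first}
and Condition (3) in \S\ref{sec:third}.

\subsection{Proof of the basis theorem}\label{sec:basis}

\subsubsection{First step: The span of the shortest segments}
For a subset $S\subseteq W$, consider the open set
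\[
C_S:=\{(x,y)\in X\times X \;:\; |x-wy|<|x-uy|\ \text{ for all } w\in S \text{ and } u\in W\setminus S\}.
\]
For a generic pair $(x,y)$, let $M_S(x,y)\subseteq\cH(x,y)$ be the span of the segments $[x,wy]$ with $w\in S$.

Call $S$ \emph{stable} if every $(x,y)\in C_S$ has a convex neighbourhood in which $M_S$ takes the same value at all generic pairs.
We then denote this value by $\cF_S(x,y)\subseteq\cH(x,y)$. The family $\cF_S$ is locally constant on $C_S$, so it is preserved by
transport along paths in $C_S$. By looking at a nearby generic pair, we see that for stable sets $S$ and $S'$:
\begin{itemize}
\item[(F1)] if $(x,y)\in C_S$, $w\in S$ and $[x,wy]\subset X$, then $[x,wy]\in\cF_S(x,y)$;
\item[(F2)] if $S\subseteq S'$ and $(x,y)\in C_S\cap C_{S'}$, then $\cF_S(x,y)\subseteq\cF_{S'}(x,y)$.
\end{itemize}
We shall prove by induction that every $S$ is stable. For $w\in W$, put
\[
D_w(x,y):=\{u\in W \;:\; |x-uy|<|x-wy|\}.
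\]
We always have $(x,y)\in C_{D_w(x,y)}$. If $D_w(x,y)$ is stable, we may thus write
\[
\cF_{<w}(x,y):=\cF_{D_w(x,y)}(x,y).
\]
At a generic pair, this is the span of the segments that are shorter than $[x,wy]$.

\subsubsection{Second step: Moving along a line}

\begin{lem}\label{line}
Let $w\in W$ and $x,x',y\in X$ be such that $[x,x']\subset X$ and $D_w(x',y)\subseteq D_w(x,y)$.
If all subsets of $D_w(x,y)$ are stable, then
\[
[x,x']\,\cF_{<w}(x',y)\subseteq\cF_{<w}(x,y).
\]
\end{lem}

\begin{proof}
For $0\le t\le1$, let $x_t:=(1-t)x'+tx$ and $E_t:=D_w(x_t,y)$. An element $u$ belongs to $E_t$ if and only if
$|x_t-wy|^2-|x_t-uy|^2>0$. This function of $t$ is affine, and by hypothesis it is positive at $1$ if it is positive at $0$.
So the set where it is positive is empty, or $[0,1]$, or of the form $(c,1]$. Hence there is a subdivision $0=t_0<\dots<t_m=1$ such that
\[
E_{t_{k-1}}\subseteq E_t=E_{t_k}\qquad\text{for } t_{k-1}<t\le t_k .
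\]
In particular every $E_t$ is stable, and $F_t:=\cF_{<w}(x_t,y)$ is constant on each interval $(t_{k-1},t_k]$.
Let $S=E_{t_{k-1}}$. For $t$ slightly larger than $t_{k-1}$, the pair $(x_t,y)$ is still in the open set $C_S$, and (F2) gives
$F_{t_{k-1}}=\cF_S(x_t,y)\subseteq F_t=F_{t_k}$. Therefore $F_0\subseteq F_1$.
\end{proof}

\subsubsection{Third step: Crossing a wall}

\begin{prop}\label{stable}
Every subset $S$ of $W$ is stable.
\end{prop}

\begin{proof}
The empty set is stable, and by induction we may assume that all proper subsets of $S$ are stable.
Given $(x,y)\in C_S$, choose open balls $U\ni x$ and $U'\ni y$ with $U\times U'\subseteq C_S$.
Pick $x_1\in U$ with $(x_1,y)$ generic, and shrink $U'$ around $y$ so that all pairs in $\{x_1\}\times U'$ are generic.
Then $M_S$ is constant on $\{x_1\}\times U'$. It is thus enough to fix an arbitrary $y\in U'$ and to show that $M_S(\,\cdot\,,y)$
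takes a single value on the complement in $U$ of the walls of $y$.

It is constant on each connected component of this complement. Two distinct walls meet in real codimension $2$, so we can pass from any
component to any other by crossing one wall at a time. So let now $x\in U$ be a point that lies on exactly one wall $L$.
For $w\in S$, let $\sigma_w^+,\sigma_w^-\in\cH(x,y)$ be the values of $[\,\cdot\,,wy]$ near $x$ on the two sides of $L$.
Since $(x,y)\in C_S$, we have $D_w(x,y)\subseteq S\setminus\{w\}$, so all subsets of $D_w(x,y)$ are stable. We claim that
\begin{equation}\label{cross}
\sigma_w^+\in R^\times\sigma_w^-+\cF_{<w}(x,y).
\end{equation}
This statement is symmetric in the two sides. By definition, $\cF_{<w}(x,y)$ is spanned by the $\sigma_u^+$ with $u\in D_w(x,y)$, and also by the
$\sigma_u^-$ with $u\in D_w(x,y)$. Hence \eqref{cross} implies that $(\sigma_w^+)_{w\in S}$ and $(\sigma_w^-)_{w\in S}$ have the same span,
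which is what we need.

Let us prove \eqref{cross}. Put $q:=wy$. If $[x,q]\subset X$, then $\sigma_w^+=\sigma_w^-$. Otherwise $[x,q]$ meets some $H\in\cA$,
in a single point $p$. Then $x\in H+\RR q$, so $L=H+\RR q$ and $H=L\cap iL$. Consequently $H$ is the only reflecting hyperplane
that meets $[x,q]$. Write $s=s_H$ and $e=e_H$. Choose a convex open neighbourhood $Y$ of $[x,q]$ that meets no other reflecting hyperplane,
an open ball $\Omega\subseteq Y$ centred at $p$, and points $x'\in[x,p]$ and $q'\in[p,q]$ in $\Omega\setminus H$.

For $0\le j\le e$, let $\gamma_j\in B(x',y)$ be a path in $\Omega\setminus H$ from $x'$ to $s^jq'$ of angle $-\pi+2\pi j/e$ around $H$,
followed by the segment $[s^jq',s^jq]$, which has angle $0$. Then $\gamma_j=\gamma_0\,\bs^j$, where $\bs$ is the braided reflection based at $q$
defined by the path $[q,q']$. The Hecke relation therefore reads
\begin{equation}\label{hecke}
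\gamma_e=a_{H,0}\,\gamma_0+\sum_{0<j<e}a_{H,j}\,\gamma_j\qquad\text{in } \cH(x',y).
\end{equation}
The elements $\sigma_w^\pm$ are represented by paths from $x$ to $q$ in $Y\setminus H$, one of angle $\pi$ and one of angle $-\pi$.
By ($*$), they are $[x,x']\gamma_e$ and $[x,x']\gamma_0$ in some order. As $a_{H,0}$ is a unit, it remains to show that
$[x,x']\gamma_j\in\cF_{<w}(x,y)$ for $0<j<e$.

For such $j$, the number $-\pi+2\pi j/e$ lies in $(-\pi,\pi)$ and is an argument of $\alpha_H(s^jq)/\alpha_H(x')$.
So the segment $[x',s^jq]$ avoids $H$ and has the same angle as $\gamma_j$. Both paths lie in the convex set $s^jY\supseteq\Omega$,
which meets no reflecting hyperplane other than $H$. By ($*$), we get $\gamma_j=[x',s^jq]$. This segment does not contain $p$, and $s$ is an isometry fixing $p$, so
\[
|x'-s^jq|<|x'-p|+|p-s^jq|=|x'-p|+|p-q|=|x'-q| .
\]
Thus $s^jw\in D_w(x',y)$. Moreover $D_w(x',y)\subseteq D_w(x,y)$, because $|x'-uy|<|x'-q|$ implies
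\[
|x-uy|<|x-x'|+|x'-q|=|x-q| .
\]
Now (F1) gives $\gamma_j\in\cF_{<w}(x',y)$, and Lemma \ref{line} gives $[x,x']\gamma_j\in\cF_{<w}(x,y)$.
\end{proof}

\subsubsection{Fourth step: The case $S=W$}
We have $C_W=X\times X$, so $\cF_W$ is preserved by transport along all paths. Let $\gamma$ be a path in $X$ from $x$ to $wy$.
By (F1), the constant path $[wy,wy]$ belongs to $\cF_W(wy,y)$, and hence $\gamma\in\gamma\,\cF_W(wy,y)=\cF_W(x,y)$.
This shows that $\cF_W(x,y)=\cH(x,y)$. So, for generic $(x,y)$, the $|W|$ segments $[x,wy]$ span $\cH(x,y)$.
Since $\cH(x,y)\cong\cH(W)$ by transport, they form a basis by Theorem \ref{span}. This proves Theorem \ref{basis}. \qed

\subsection{Proof of the first condition}\label{sec:first}
We now use Proposition \ref{stable} for $S=W\setminus\{1\}$. Write
\[
C:=C_{W\setminus\{1\}}\qquad\text{and}\qquad \cN:=\cF_{W\setminus\{1\}} .
\]
A pair $(x,y)$ lies in $C$ when $y$ is the unique point of $Wy$ farthest from $x$. Since $Wy$ lies on a sphere centred at $0$,
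we have $(-y,y)\in C$ for all $y\in X$. Let $\rho_y\in B(y,-y)$ be the half turn $t\mapsto\exp(\pi i t)y$, $0\le t\le1$, and set
\[
N_y:=\rho_y\,\cN(-y,y)\subseteq\cH(y,y).
\]

\begin{lem}\label{kernel}
We have $N_{y_0}=\ker\tau$, and $\gamma^{-1}N_y\,\gamma=N_{y'}$ for all $y,y'\in X$ and $\gamma\in B(y,y')$.
\end{lem}

\begin{proof}
Take $\theta$ so close to $\pi$ that $(\exp(it)y_0,y_0)\in C$ for $\theta\le t\le\pi$. Transport along this path gives
$N_{y_0}=c_\theta\,\cN(x_\theta,y_0)$. This is the span of the $T_{b_w}$ with $w\ne1$, that is, $\ker\tau$.

For $g\in W$, the map $(x,y)\mapsto(gx,gy)$ preserves $C$, and at generic pairs we have $[x,wy]=[gx,(gwg^{-1})gy]$ in $\cH(x,y)$.
So $\cN(gx,gy)=\cN(x,y)$ at the generic pairs of $C$, and hence on all of $C$. It follows that $N_y$ depends only on the orbit of $y$.
We may therefore assume that $\gamma$ is a path in $X$ from $y$ to $y'$. Let $\tilde\gamma$ be the path $t\mapsto-\gamma(t)$.
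The homotopy $(t,t')\mapsto\exp(\pi it')\gamma(t)$ shows that $\rho_y\,\tilde\gamma=\gamma\,\rho_{y'}$. As the path $(\tilde\gamma,\gamma)$ stays in $C$, we obtain
\[
\gamma^{-1}N_y\,\gamma=\rho_{y'}\,\tilde\gamma^{-1}\cN(-y,y)\,\gamma=\rho_{y'}\,\cN(-y',y')=N_{y'} .\qedhere
\]
\end{proof}

\subsubsection{The trace property}
Let $b\in B(W)$. Conjugation by $T_b$ fixes $1$ and, by Lemma \ref{kernel}, preserves $\ker\tau$. Since $\cH(W)=R\cdot 1\oplus\ker\tau$, it preserves $\tau$.
Thus $\tau(T_bh)=\tau(hT_b)$ for all $h\in\cH(W)$. The $T_b$ span $\cH(W)$, so the form $(h,h')\mapsto\tau(hh')$ is symmetric.

\subsubsection{Non-degeneracy}
Choose $x$ such that $(x,y_0)$ is generic and the distances from $x$ to the points of $Wy_0$ are pairwise distinct;
this excludes only finitely many real hyperplanes. Number these points $q_1,\ldots,q_n$, where $n=|W|$, by increasing distance from $x$.
Fix $\gamma\in B(y_0,x)$ and define elements of $\cH(W)$ by
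\[
h_k:=\rho_{q_k}\,[-q_k,x]\,\gamma^{-1},\qquad h'_j:=\gamma\,[x,q_j]\qquad(1\le j,k\le n).
\]
We show that the matrix $(\tau(h_kh'_j))_{k,j}$ is triangular with units on the diagonal. Fix $k$ and put $y:=q_k$, so that
\[
h_kh'_j=\rho_y\,[-y,x]\,[x,q_j]\qquad\text{and}\qquad N_y=N_{y_0}=\ker\tau .
\]

Suppose that $j<k$. Then $[x,q_j]\in\cF_{<1}(x,y)$. We have $D_1(x,y)\subseteq W\setminus\{1\}=D_1(-y,y)$, so Lemma \ref{line} gives
$[-y,x][x,q_j]\in\cF_{<1}(-y,y)=\cN(-y,y)$. Hence $\tau(h_kh'_j)=0$.

Suppose that $j=k$. For every point $x'\ne-y$ of $[-y,x]$ and every $H \in \cA$, the imaginary part of $\alpha_H(x')/\alpha_H(y)$ is a positive multiple of that of
$\alpha_H(x)/\alpha_H(y)$, and so is not zero. All the segments $[x',y]$ therefore lie in $X$, whence $[x',x][x,y]=[x',y]$.
The segment $[-y,x]$ meets each wall of $y$ at most once, since $x$ is on no wall. So we can take $x'$ close to $-y$ with $(x',y)$ generic and
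$[-y,x']\times\{y\}\subset C$. By Theorem \ref{basis},
\[
\cH(x',y)=R\,[x',y]\oplus\cN(x',y).
\]
Multiplying on the left by $\rho_y[-y,x']$, we get $\cH(W)=R\,h_kh'_k\oplus\ker\tau$. As $\tau$ is onto, $\tau(h_kh'_k)$ is a unit.

Thus $\det(\tau(h_kh'_j))\in R^\times$. If $A$ is the Gram matrix of $\tau$ in a basis of $\cH(W)$, then $(\tau(h_kh'_j))=PAQ$ for
some $n\times n$ matrices $P$ and $Q$ over $R$. Hence $\det A\in R^\times$, and Condition (1) holds.

\subsection{Proof of the third condition}\label{sec:third}
Define $\iota\colon\cH(x,y)\to\cH(y,x)$ by $\iota(\sum r_\gamma\gamma):=\sum r_\gamma^*\,\gamma^{-1}$. This is well defined because
\[
\prod_k(\bs^{-1}-{\rm v}_{H,k}^{-1})=P_H(\bs)\prod_k(-{\rm v}_{H,k}^{-1}\,\bs^{-1}).
\]
The map $\iota$ reverses products, so it is compatible with transport. The set $C$ is preserved by the exchange of $x$ and $y$, since
$|x-wy|=|y-w^{-1}x|$. At a generic pair we have $\iota([x,wy])=[wy,x]=[y,w^{-1}x]$. Therefore $\iota(\cN(x,y))=\cN(y,x)$ at the generic pairs of $C$,
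and hence on all of $C$.

Take $y=y_0$ and $N:=N_y=\ker\tau$. We have $\rho_y\,\rho_{-y}=\bpi$, and $N_{-y}=\rho_y^{-1}N\rho_y$ by Lemma \ref{kernel}. So
\[
\iota(N)=\cN(y,-y)\,\rho_y^{-1}=\rho_{-y}^{-1}\,N_{-y}\,\rho_y^{-1}=\rho_{-y}^{-1}\,\rho_y^{-1}N=T_{\bpi}^{-1}N .
\]
Let $b\in B(W)$. The element $T_{b^{-1}}-\tau(T_{b^{-1}})$ lies in $N$. Applying $\iota$ and multiplying by $T_{\bpi}$, we find that
$T_{\bpi}T_b-\tau(T_{b^{-1}})^*\,T_{\bpi}$ lies in $N$. Since $\tau$ is a trace, this says that
\[
\tau(T_{b\bpi})=\tau(T_{b^{-1}})^*\,\tau(T_{\bpi}).
\]
For $b=\bpi^{-1}$ we get $1=\tau(T_{\bpi})^*\,\tau(T_{\bpi})$, so $\tau(T_{\bpi})$ is a unit and we may divide by it.
This proves Condition (3) and completes the proof of Theorem \ref{main}. \qed

\subsection{Further results and remarks}
Theorem \ref{basis} and the definition of $\tau$ also give case-free proofs of the other two conjectures.

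\begin{cor}
The BMR freeness conjecture and the lifting conjecture are true for every complex reflection group.
\end{cor}

\begin{rem}
If $w\in W$ is the scalar $\exp(i\varphi)$, with $0\le\varphi<2\pi$, then $b_w$ is the arc $t\mapsto\exp(it)y_0$, $0\le t\le\varphi$.
For a cyclic group of order $e$ acting on $\CC$, our basis is therefore $1,T_{\bs},\ldots,T_{\bs}^{e-1}$.
For $G_{13}$, whose centre has order $4$, it contains the central elements denoted by $1,z,z^2,z^3$ in \cite{BCC}.
By the uniqueness statement of \cite[2.1]{BMM}, our map $\tau$ is the one computed in \cite{BCC}, although the two bases are constructed differently.
\end{rem}

\begin{thebibliography}{HKTY2}

\bibitem[AlBa]{AB} D.~Allcock, T.~Basak, \emph{Geometric generators for braid-like groups}, Geom. Topol. {\bf 20} (2016), 747--778.

\bibitem[BCC]{BCC} C.~Boura, E.~Chavli, M.~Chlouveraki, \emph{The BMM symmetrising trace conjecture for the exceptional 2-reflection groups of rank 2}, arXiv:1810.13370.

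\bibitem[BCCK]{BCCK} C.~Boura, E.~Chavli, M.~Chlouveraki, K.~Karvounis, \emph{The BMM symmetrising trace conjecture for groups $G_4$, $G_5$, $G_6$, $G_7$, $G_8$}, arXiv:1802.07482.

\bibitem[BMM]{BMM} M.~Brou\'e, G.~Malle, J.~Michel, \emph{Towards Spetses I}, Transform. Groups {\bf 4} (1999), 157--218.

\bibitem[BMR]{BMR} M.~Brou\'e, G.~Malle, R.~Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. reine angew. Math. {\bf 500} (1998), 127--190.

\bibitem[Cha]{Ch17} E.~Chavli, \emph{The BMR freeness conjecture for the tetrahedral and octahedral families}, Comm. Algebra {\bf 46} (2018), 386--464.

\bibitem[CCPP]{CCPP} E.~Chavli, M.~Chlouveraki, G.~Pfeiffer, K.~Psaromiligkos, \emph{The BMM symmetrising trace conjecture holds for all complex reflection groups}, arXiv:2611.21912.

\bibitem[ChPf]{ChPf} E.~Chavli, G.~Pfeiffer, \emph{The BMM symmetrising trace conjecture for families of complex reflection groups of rank two}, arXiv:2503.05259.

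\bibitem[Gr]{Gr} M.~Grinberg, \emph{A generalization of Springer theory using nearby cycles}, arXiv:math/9802042.

\bibitem[GVX1]{GVX1} M.~Grinberg, K.~Vilonen, T.~Xue, \emph{Nearby cycle sheaves for symmetric pairs}, arXiv:1805.02794.

\bibitem[GVX2]{GVX2} M.~Grinberg, K.~Vilonen, T.~Xue, \emph{Nearby cycle sheaves for stable polar representations}, arXiv:2012.14522.

\bibitem[HKTY1]{HKTY1} K.~Honda, R.~Krutowski, Y.~Tian, T.~Yuan, \emph{Morse theory of loop spaces and Hecke algebras}, arXiv:2503.07543.

\bibitem[HKTY2]{HKTY2} K.~Honda, R.~Krutowski, Y.~Tian, T.~Yuan, \emph{Obstructions to smoothing orbicurves and orbifold Hecke algebras}, arXiv:2607.11572.

\bibitem[MalMi]{MM10} G.~Malle, J.~Michel, \emph{Constructing representations of Hecke algebras for complex reflection groups}, LMS J. Comput. Math. {\bf 13} (2010), 426--450.

\bibitem[Mar]{Mar} I.~Marin, \emph{The freeness conjecture for Hecke algebras of complex reflection groups, and the case of the Hessian group $G_{26}$}, J. Pure Appl. Algebra {\bf 218} (2014), 704--720.

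\bibitem[ShTo]{ShTo} G.~C.~Shephard, J.~A.~Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. {\bf 6} (1954), 274--304.

\bibitem[St]{St} R.~Steinberg, \emph{Differential equations invariant under finite reflection groups}, Trans. Amer. Math. Soc. {\bf 112} (1964), 392--400.

\end{thebibliography}

\end{document}
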